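\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}\newcommand{\MM}{\mathcal M}
\newcommand{\fq}{\mathfrak q}\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fl}{\mathfrak l}\newcommand{\fL}{\mathfrak L}
\newcommand{\fn}{\mathfrak n}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fP}{\mathfrak P}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\End}{\operatorname{End}}
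\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\rec}{\operatorname{rec}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Nm}{\operatorname{N}}

\begin{document}
\title[Cube sums and potential density]{Cube sums over number fields and potential density for CM fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Birch and Swinnerton-Dyer conjecture predicts that there is one number field in which all rational numbers are sums of two cubes. We prove that, for every $\varepsilon>0$, one number field serves for all products of primes taken from a set of density greater than $1-\varepsilon$. The analogous statement holds for twists of prime power order of any CM abelian variety. We deduce Campana's potential density conjecture for a class of isotrivial abelian fibrations whose base and fibres may have any dimension. In particular, for every $n$, rational points are potentially dense on the surfaces $x^3+y^3+z^n=1$ and $x^2+y^4+z^n=1$. The proofs are unconditional. They compare twisted and ordinary traces of CM points on Shimura curves, and use neither Selmer groups nor values of $L$-functions.
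\end{abstract}

\maketitle

\section{Introduction}

Sylvester's conjecture, that the primes congruent to $4,7,8$ modulo $9$ are sums of two rational cubes, is now a theorem. After an announcement of Elkies and partial results of Dasgupta and Voight \cite{DV}, it was proved by Yin \cite{Yin47} and by Burungale and Tian \cite{BT}. Yin \cite{Yin} then gave a short proof for the class $8$. Much more should be true. If $3\nmid n$, the curves $x^3+y^3=3n$ and $x^3+y^3=9n$ have opposite root numbers \cite{BS}. So the BSD conjecture predicts that \emph{every} nonzero rational number is a sum of two cubes in $\Q(\sqrt[3]3)$, in infinitely many ways. The points over this field would then be Zariski dense on every surface
\begin{equation}\label{eq:surface}
x^3+y^3=P(t),\qquad 0\ne P\in\Q[t].
\end{equation}

Rational points on a variety over $\Qb$ are called \emph{potentially dense} if the points over some number field are Zariski dense. The total space of a family of abelian varieties over a rational base is special in the sense of Campana, so his conjecture \cite{Cam} contains the following.

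\begin{conjecture}[Campana]\label{conj}
Rational points are potentially dense on the total space of any abelian variety over $\Qb(t_1,\dots,t_k)$.
\end{conjecture}

For elliptic surfaces this is known in the rational and K3 cases, the latter by Bogomolov and Tschinkel \cite{BoT}. The geometric method needs a non-torsion section, or a suitable multisection of genus at most one, and there is no general source of these in Kodaira dimension one. The descent method of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS} treats certain pencils, assuming Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups. When all singular fibres are rational, the first assumption can often be replaced by the theorem of Green, Tao and Ziegler, as in \cite{HSW}. For elliptic curves over $\Q$, the second can be replaced by the converse theorems announced in \cite{Kriz,FW,OA}; see also \cite{BTn}. These tools do not reach polynomials $P$ with many nonlinear factors, or CM fibres in general. Density theorems for the family of all twists do not help either, since the values of $P$ are too sparse.

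In this paper we prove Conjecture \ref{conj} for a class of fibrations with CM fibres. The general statements are Theorems \ref{thm:A} and \ref{thm:B}. Here are three special cases.

\begin{theorem}\label{thm:intro}\leavevmode
\begin{enumerate}
\item Let $N\ge3$ be a prime power and $\varepsilon>0$. There are a number field $H$ and a set $\BB$ of primes of density less than $\varepsilon$ with the following property. For every positive integer $n$ with no prime factor in $\BB$, the $H$-points of the Jacobian of $x^N+y^N=n$ are Zariski dense. For $N=3$, every such $n$ is thus a sum of two cubes in $H$.
\item If the roots of $P$ lie in a CM field, then rational points are potentially dense on \eqref{eq:surface}. This applies to every $P$ with abelian Galois group and to every $P$ with only real roots.
\item For every $n\ge1$, rational points are potentially dense on $x^3+y^3+z^n=1$ and on $x^2+y^4+z^n=1$.
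\end{enumerate}
\end{theorem}

Our starting point is the principle used in \cite{Yin}: a twisted trace of a CM point is congruent modulo $\sqrt{-3}$ to the ordinary trace, so it cannot vanish if the ordinary trace is indivisible. Arguments of this kind go back to Heegner and Birch. Kriz and Li \cite{KL} propagated nonvanishing through primes with unit Euler factor. Kriz and Nordentoft \cite{KN} showed, for central $L$-values, that indivisibility can be traded for finitely many auxiliary twists, and Section \ref{ss:trace} uses a variant of their idea. The new point is that the primes with unit Euler factor can be given density arbitrarily close to one. For this we work over a large totally real field, and project the CM points to a character of large order. The remaining primes are so few that an elementary sieve avoids them, and prime values of polynomials are not needed.

We do not prove the full prediction. The method cannot remove the set $\BB$, and it says nothing about points over $\Q$ itself. Sextic twists, and \eqref{eq:surface} for arbitrary $P$, also remain open.

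\subsection*{Organization of the paper}
Section \ref{sec:main} sets up the fields and the CM points and states the main theorems. Section \ref{sec:nontorsion} finds a non-torsion character component. Section \ref{sec:good} shows that most of its Euler factors are units. Section \ref{sec:proof} proves the main theorems, and Section \ref{sec:example} deduces Theorem \ref{thm:intro}.

\subsection*{Use of AI}
The arguments and the text were produced by an AI system. No machine computation enters the proofs.

\section{The main results}\label{sec:main}

\subsection{The twists}\label{ss:twists}

Fix $\Qb\subset\C$ and write $G_L=\Gal(\Qb/L)$. Let $N>1$ be a power of a prime $p$. Let $A/\Qb$ be a nonzero CM abelian variety, that is, one whose simple factors have complex multiplication. Let
\[
\iota:\mu_N\longrightarrow\operatorname{Aut}(A)
\]
be a homomorphism. Fix a model of $(A,\iota)$ over a number field containing $\mu_N$. For a finite extension $H$ of this field and $\delta\in H^\times$, put $\chi_\delta(\sigma)=\sigma(\sqrt[N]\delta)/\sqrt[N]\delta$. The twist $A_\delta$ satisfies
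\begin{equation}\label{eq:twist}
A_\delta(H)=\{R\in A(\Qb):\ \sigma R=\iota(\chi_\delta(\sigma))R\ \text{ for all }\sigma\in G_H\}.
\end{equation}
For a nonzero polynomial $P(t_1,\dots,t_k)$ with $k\ge1$, put
\[
Y(A,P)=\bigl(A\times\{w^N=P(t)\ne0\}\bigr)/\mu_N,\qquad \zeta(R,w,t)=(\iota(\zeta)R,\zeta w,t).
\]
Its fibre over $t$ is $A_{P(t)}$.

Let $A_0$ be a simple factor of $A$, with CM field $M_0=\End(A_0)\otimes\Q$ and CM type $\Phi$. The $M_0[\mu_N]$-module $\Hom(A_0,A)\otimes\Q$ is a direct sum of fields. Hence $A$ is equivariantly isogenous to a product of pairs of the form
\begin{equation}\label{eq:basic}
A=A_0\otimes_{M_0}M,\qquad \iota:\mu_N\to M^\times,
\end{equation}
where $M/M_0$ is a finite field extension and the tensor product is taken up to isogeny. \emph{The constructions below are made for a pair \eqref{eq:basic}.}

\subsection{The auxiliary fields}

Fix a totally real number field $F_0$ and $0<\varepsilon<1$. Let $K_0$ be a CM field, Galois over $\Q$, which contains $F_0$, $\mu_N$ and a copy of $M_0$. Choose $s\ge1$ with
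\[
[K_0:\Q]\,2^{-s}<\varepsilon/2 .
\]
Let $C_s$ be the maximal real subfield of $\Q(\mu_{2^{s+2}})$. It is cyclic of degree $2^s$. Put $K=K_0C_s$, let $F$ be its maximal real subfield, and write $\Gal(K/F)=\{1,c\}$. Then $[F:\Q]$ is even and $c$ is central in $\Gal(K/\Q)$.

The next lemma says that, above most rational primes, all primes of $F$ split in $K$. Forced splitting plays a similar role in the root number examples of \cite{DD}.

\begin{lemma}\label{lem:split}
The set of $g\in G_\Q$ such that $c$ is a power of $g|_K$ has Haar measure less than $\varepsilon/2$.
\end{lemma}

\begin{proof}
At most $[K_0:\Q]$ elements of $\Gal(C_s/\Q)$ have order at most $[K_0:\Q]$. So we may suppose that $g|_{C_s}$ has order $2^a>[K_0:\Q]$. If $g^j|_K=c$, then $2^a\mid j$, because $C_s$ is real. Hence $g^j|_{K_0}$ has odd order. But $c|_{K_0}$ has order two.
\end{proof}

\subsection{The Shimura curve and its CM points}

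A hat denotes finite ad\`eles. Choose a finite place $v_0$ of $F$ inert in $K$. Let $D/F$ be the quaternion algebra ramified exactly at $v_0$ and at the real places other than the one given by $F\subset\C$. Fix an embedding $K\subset D$ and a maximal order $\OO_D\supset\OO_K$. For a compact open subgroup $U=\prod U_v\subset\widehat\OO_D^\times$, let $X/F$ be the Shimura curve with
\[
X(\C)=D^\times\backslash\bigl((\C\setminus\mathbb R)\times\widehat D^\times\bigr)/U .
\]
Let $\tau\in\C\setminus\mathbb R$ be a fixed point of $K^\times$. Its stabilizer in $D^\times$ is $K^\times$. We use the following standard facts; see \cite{Car1} and \cite[\S\S1--2]{Nek}.
\begin{itemize}
\item The curve $X$ is smooth, projective and connected over $F$. The geometric component containing $[\tau,g]$ depends only on the reduced norm of $g$ modulo the reduced norms of $U$.
\item With a suitable sign convention for the surjective Artin map $\rec:\widehat K^\times\to\Gamma:=\Gal(K^{\rm ab}/K)$, the points $[\tau,g]$ are defined over $K^{\rm ab}$ and
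\begin{equation}\label{eq:rec}
\rec(a)[\tau,g]=[\tau,ag].
\end{equation}
\item At primes $\fq\ne v_0$ where $U_\fq$ is maximal, the Hecke operators $T_\fq$ induce endomorphisms of $J=\operatorname{Pic}^0(X)$ over $F$. They generate a commutative semisimple $\Q$-algebra $\mathbb T$.
\end{itemize}

\begin{proposition}\label{prop:param}
For a suitable $U$, there are an abelian variety $B/K$ and a surjection $\pi:J_K\to B$ with the following properties.
\begin{enumerate}
\item The ring $\OO_{M_0}$ acts on $B$ over $K$, and $B_{\Qb}$ is $M_0$-linearly isogenous to $A_0^{n_0}$ for some $n_0\ge1$.
\item The algebra $\mathbb T$ acts on $B$ up to isogeny, compatibly with $\pi$, and commutes with $M_0$.
\item There are an integer $\kappa\ge1$ and a finite $K$-morphism $f:X_K\to B$ such that $f(x')-f(x)=\kappa\,\pi(x'-x)$ whenever $x,x'$ lie on the same geometric component.
\end{enumerate}
\end{proposition}

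\begin{proof}
\emph{1. The factor $A_0$.} The field $K$ contains the reflex field of $(M_0,\Phi)$. By \cite{Weil}, there is an algebraic Hecke character $\psi$ of $K$ whose infinity type is the CM type induced from the reflex type. By the main theorem of complex multiplication \cite{Shi}, the $p$-adic characters attached to $\psi$ and $\psi^c$ agree, on an open subgroup of $G_K$, with characters occurring in $H^1(A_0,\Qb_p)$.

After twisting $\psi$ by a character of finite order, we may assume that $\psi_{v_0}$ does not factor through the norm to $F_{v_0}$. The automorphic induction of $\psi$ to $\mathrm{GL}_2/F$ is then cuspidal of parallel weight two and supercuspidal at $v_0$. So it transfers to $D^\times$ \cite{JL}. Choose $U$ fixing a nonzero vector of the transfer. The associated two-dimensional Galois representation, which is induced from $\psi$, occurs in $H^1(X_{\Qb},\Qb_p)$ up to a twist of finite order \cite{Car2}. Thus the Tate modules of $J$ and $A_0$ share a constituent over some number field. By Faltings' theorem \cite{Fal}, $\Hom(J_{\Qb},A_0)\ne0$.

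\emph{2. The quotient.} Let $B$ be the maximal quotient of $J_{\Qb}$, with connected kernel, that is isogenous to a power of $A_0$. An element of $G_F$ carries $\Phi$ to $\Phi$ or $\overline\Phi$, so it preserves the isogeny class of $A_0$. Hence $B$ is defined over $F$. Endomorphisms of $J$ descend to $B$, and they commute with the centre $M_0$ of $\End(B_{\Qb})\otimes\Q$.

An element of $G_K$ acts on this centre by an automorphism $\alpha$. It fixes the eigenvalues of $M_0$ on the Lie algebra, because they lie in $K$. Therefore $\Phi\alpha=\Phi$. Since $A_0$ is simple, $\Phi$ is primitive, and $\alpha=1$.

\emph{3. The morphism.} Take a nonzero effective $F$-rational divisor on $X$. It has the same degree $\kappa$ on all geometric components. Let $\xi_x$ be its part on the component of $x$, and put $f(x)=\pi(\kappa x-\xi_x)$. This morphism is defined over $F$. It is nonconstant on some component since $\pi\ne0$, and hence on all components since $X$ is connected over $F$. So $f$ is finite. Finally, replace $B_K$ by a $K$-isogenous variety on which $\OO_{M_0}$ acts.
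\end{proof}

Let $S$ be a finite set of finite places of $F$ containing $v_0$, the places above $p$, and those where $U_v$ is not maximal. Suppose that $\fq\notin S$ splits in $K$ as $\fQ\overline\fQ$. Identify $\OO_{D,\fq}$ with $\mathrm M_2(\OO_{F,\fq})$ so that $K_\fq=K_\fQ\times K_{\overline\fQ}$ is the diagonal algebra. Choose a uniformizer $\varpi$ of $F_\fq$ and put
\[
g_{\fq,i}=\begin{pmatrix}\varpi^i&1\\0&1\end{pmatrix},\qquad
\sigma_\fQ=\rec(\varpi,1),\qquad \sigma_{\overline\fQ}=\rec(1,\varpi).
\]
Direct multiplication gives
\begin{equation}\label{eq:stab}
K_\fq^\times\cap g_{\fq,i}U_\fq g_{\fq,i}^{-1}
=\{(\alpha,\beta)\in\OO_{K,\fq}^\times:\ \alpha\equiv\beta \bmod \varpi^i\}.
\end{equation}
Let $k_\fq$ be the residue field. For $b\in k_\fq^\times$, identified with its Teichm\"uller lift, put $\sigma_b=\rec(b,1)$.

Let $x=[\tau,g]$, where $g$ has trivial component at $\fq$, and let $x'=[\tau,gg_{\fq,1}]$. The divisor $T_\fq x$ is the sum of the right translates of $x$ by
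\[
\begin{pmatrix}1&0\\0&\varpi\end{pmatrix},\qquad
\begin{pmatrix}\varpi&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}\varpi&b\\0&1\end{pmatrix}\in
\begin{pmatrix}b&0\\0&1\end{pmatrix}g_{\fq,1}U_\fq\quad(b\in k_\fq^\times).
\]
So \eqref{eq:rec} gives the usual norm relation
\begin{equation}\label{eq:norm}
\sum_{b\in k_\fq^\times}\sigma_bx'=(T_\fq-\sigma_\fQ-\sigma_{\overline\fQ})\,x .
\end{equation}

Fix an odd prime $\ell$ which splits completely in $K$ and lies below no place of $S$. Fix a prime $\fl=\fL\overline\fL$ of $F$ above it. Define
\[
x^{(i)}=[\tau,g_{\fl,i}]\quad(i\ge1),\qquad \gamma=\rec\bigl((1+\ell,1)_\fl\bigr).
\]
The element $\gamma$ lies in the pro-$\ell$ part of the inertia group at $\fL$. It moves each point $[\tau,g]$ within its geometric component.

\subsection{The statements}

In both theorems $(A,\iota)$ is any pair as at the beginning of Section \ref{ss:twists}, and $F_0$ is any totally real number field.

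\begin{theorem}\label{thm:A}
Let $\varepsilon>0$ and $r_0\ge1$. There is a set $\BB$ of rational primes, of natural density less than $\varepsilon$, with the following property. For every finite set $\Sigma$ of rational primes there is a number field $H$ such that $A_\delta(H)$ is Zariski dense in $A_\delta$, and has rank at least $r_0$, for all $\delta\in F_0^\times$ that are units at the primes above $\BB\setminus\Sigma$.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $0\ne P\in F_0[t_1,\dots,t_k]$. Suppose that each irreducible factor of $P$ over $F_0$ is a product of linearly independent polynomials of degree one over $\Qb$. Then rational points are potentially dense on $Y(A,P)$.
\end{theorem}

For $k=1$ the hypothesis says that the irreducible factors of $P$ over $F_0$ have degree at most two. Their number and multiplicities are arbitrary.

The proof has four steps. We find a character $\nu$, highly ramified at $\fL$, at which some $x^{(i)}$ has a non-torsion component (Proposition \ref{prop:nu}). On this component, the operator on the right of \eqref{eq:norm} is a $p$-adic unit above almost all rational primes (Proposition \ref{prop:density}). Among the CM points with such conductors we choose one that is least divisible. Its ordinary traces are then no more divisible than the point itself, so the twisted traces are nonzero (Proposition \ref{prop:trace}). Finally we sieve the values of $P$ (Proposition \ref{prop:sieve}).

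\section{A character component of the CM points is not torsion}\label{sec:nontorsion}

Put $h=[\widehat F^\times:F^\times(\widehat F^\times\cap U)]$, a finite number. Fix a place $w\notin S$ of $F$ inert in $K$. Let $\LL\subset K^{\rm ab}$ be the fixed field of
\[
\rec\bigl((\widehat F^\times\cap U)\cdot\OO_{K,w}^\times\bigr).
\]
Every point $[\tau,g]$ with $g_w=1$ is defined over $\LL$. This includes all the CM points that we shall use. The arguments of this section follow \cite{NS}.

\begin{lemma}\label{lem:torsion}
The torsion subgroup of $B(\LL)$ is finite. The quotient $B(\LL)/{\rm tors}$ is an increasing union of finitely generated saturated $\OO_{M_0}$-submodules.
\end{lemma}

\begin{proof}
The group $K_w^\times$ is generated by $\OO_{K,w}^\times$ and a uniformizer of $F_w$. The $h$-th power of this uniformizer acts trivially on $\LL$. Hence $\LL$ embeds in a finite extension of $K_w$, over which $B$ has finite torsion.

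Let $n_1$ be the order of $B(\LL)_{\rm tors}$, and let $L\subset\LL$ be finite over $K$. Suppose that a nonzero multiple of $R\in B(\LL)$ lies in $B(L)$. Then $\sigma R-R$ is torsion for all $\sigma\in G_L$, so $n_1R\in B(L)$. By the Mordell--Weil theorem, the saturation of $B(L)$ is finitely generated.
\end{proof}

Fix an embedding $M\subset\Qb_p$ and put
\[
V=B(\LL)\otimes_{\OO_{M_0}}\Qb_p .
\]
A point of $B(\LL)$ has nonzero image in $V$ exactly when it has infinite order. The actions of $\Gamma$ and $\mathbb T$ on $V$ commute, and every vector has an open stabilizer in $\Gamma$.

Write $\Gamma=\Gamma_p\times\Gamma'$, where $\Gamma_p$ is pro-$p$ and $\Gamma'$ has order prime to $p$. A character $\nu:\Gamma'\to\Qb_p^\times$ of finite order defines a projector $e_\nu$ on $V$. We extend $\nu$ to $\Gamma$ trivially on $\Gamma_p$. Each of the finitely many homomorphisms $a:\mathbb T\to\Qb_p$ defines a projector $e_a$. We write $a_\fq=a(T_\fq)$.

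\begin{proposition}\label{prop:nu}
For every power $e$ of $\ell$ there are $i$, $a$ and $\nu$ such that
\[
\nu(\gamma)^e\ne1,\qquad e_\nu e_a\,\pi\bigl(\gamma x^{(i)}-x^{(i)}\bigr)\ne0 .
\]
The character $\nu$ is unramified outside $S\cup\{\fl\}$, and $\nu^h$ is trivial on $\rec(\widehat F^\times)$.
\end{proposition}

\begin{proof}
\emph{1. The orbits grow.} Suppose that $\gamma^j$ fixes $x^{(i)}$. By \eqref{eq:rec}, the id\`ele $((1+\ell)^j,1)_\fl$ is the product of some $\alpha\in K^\times$ and an element of $\widehat K^\times\cap g_{\fl,i}Ug_{\fl,i}^{-1}$. The latter group is compact, so $\alpha$ is a unit. Hence $\alpha/\bar\alpha$ is a root of unity. By \eqref{eq:stab}, it is congruent to $(1+\ell)^j$ modulo $\fL^i$. Therefore
\[
(1+\ell)^{j\,|\mu(K)|}\equiv1\pmod{\ell^i}.
\]
So the size of the $\gamma$-orbit of $x^{(i)}$ tends to infinity with $i$. Since $f$ is finite, the same is true of the $\gamma^e$-orbit of $f(x^{(i)})$.

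\emph{2. The projection.} If $(\gamma^e-1)f(x^{(i)})$ is torsion, this last orbit lies in one coset of the finite group $B(\LL)_{\rm tors}$. Thus, for large $i$, the image of $f(x^{(i)})$ in $V$ is not fixed by $\gamma^e$. Hence $e_\nu e_af(x^{(i)})\ne0$ for some $a$ and some $\nu$ with $\nu(\gamma)^e\ne1$. Applying $\gamma-1$ and using Proposition \ref{prop:param}(3) gives the first assertion.

Finally, $\nu$ is trivial on the stabilizer of $x^{(i)}$. This stabilizer contains the images of $\widehat F^\times\cap U$ and of $\OO_{K,v}^\times$ for $v\notin S\cup\{\fl\}$.
\end{proof}

\section{The Euler factors are units at almost all primes}\label{sec:good}

\subsection{The choice of the character}

The eigenvalues of the operators $T_\fq$ on $J$ are integers of a fixed number field. Choose a finite field $k_0\subset\overline\F_p$ containing all their reductions, and all the roots of $T^h-1$. Put
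\[
m=|k_0|^2-1 .
\]
This number does not depend on $e$. Now choose a power $e$ of $\ell$ with
\begin{equation}\label{eq:e}
[K:\Q]\,m/e<\varepsilon/2,\qquad e\ge n_0r_0,
\end{equation}
and fix $i,a,\nu$ as in Proposition \ref{prop:nu}. The order of $\nu(\gamma)$ is a power of $\ell$ greater than $e$.

Let $\OO$ be the ring of integers of a finite extension of $\Q_p$ containing $M$, all the Hecke eigenvalues and the values of $\nu$. Let $\lambda$ be a uniformizer of $\OO$.

Call a prime $\fq$ of $F$ \emph{good} if $\fq\notin S$, $\fq\nmid\ell$, $\fq$ splits in $K$, and $\nu(\sigma_\fQ)^m\ne1$ for both primes $\fQ$ above $\fq$. Let $\BB$ be the set of rational primes lying below a prime that is not good.

\begin{lemma}\label{lem:unit}
If $\fq$ is good, then $a_\fq-\nu(\sigma_\fQ)-\nu(\sigma_{\overline\fQ})\in\OO^\times$.
\end{lemma}

\begin{proof}
Otherwise $\nu(\sigma_\fQ)$ is a root modulo $\lambda$ of $T^2-a_\fq T+\nu(\sigma_\fQ\sigma_{\overline\fQ})$. Since $\sigma_\fQ\sigma_{\overline\fQ}\in\rec(\widehat F^\times)$, the constant term is an $h$-th root of unity. So the reduced polynomial has coefficients in $k_0$, and $\nu(\sigma_\fQ)^m\equiv1\pmod\lambda$. The order of $\nu$ is prime to $p$. Hence $\nu(\sigma_\fQ)^m=1$, a contradiction.
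\end{proof}

\subsection{The density of the exceptional primes}

We must control every prime of $K$ above a given rational prime, and these usually have degree greater than one. So we apply the Chebotarev theorem over $\Q$.

\begin{proposition}\label{prop:density}
The set $\BB$ has a natural density, which is less than $\varepsilon$.
\end{proposition}

\begin{proof}
Regard $\nu$ as a character of $G_K$. For $g\in G_\Q$, let $d(g)$ be the order of $g|_K$. Let $Z_1\subset G_\Q$ be the set in Lemma \ref{lem:split}, and put
\[
Z_2=\{g\in G_\Q\setminus Z_1:\ \nu(g^{d(g)})^m=1\}.
\]
The set $Z_1$ is stable under conjugation by $G_\Q$, and $Z_2$ is stable under conjugation by $G_K$. Let $Z$ be the union of $Z_1$ and of the at most $[K:\Q]$ conjugates of $Z_2$. It is the inverse image of a union of conjugacy classes in a finite quotient of $G_\Q$.

Let $q$ be a sufficiently large prime, with Frobenius element $g\in G_\Q$. All primes of $F$ above $q$ split in $K$ exactly when $g\notin Z_1$. The Frobenius elements of the primes of $K$ above $q$ are the $G_\Q$-conjugates of $g^{d(g)}$. So $q\in\BB$ if and only if $g\in Z$. By the Chebotarev theorem, Lemma \ref{lem:split} and \eqref{eq:e}, it suffices to show that $Z_2$ has measure at most $m/e$.

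Fix $g\notin Z_1$ and put $d=d(g)$. For $u\in G_K$ we have $d(ug)=d$ and
\begin{equation}\label{eq:transfer}
\nu\bigl((ug)^d\bigr)=\nu_g(u)\,\nu(g^d),\qquad
\nu_g(u)=\prod_{j=0}^{d-1}\nu(g^jug^{-j}).
\end{equation}
Suppose that $u$ lies in an inertia group above $\fL$. Then $g^jug^{-j}$ lies in an inertia group above $g^j\fL$. For $0<j<d$ we have $g^j|_K\notin\{1,c\}$. Since $\ell$ splits completely in $K$, the prime $g^j\fL$ is different from $\fL$ and $\overline\fL$, so $\nu$ is unramified there. Thus $\nu_g$ agrees with $\nu$ on inertia at $\fL$.

It follows that the character $\nu_g$ has order greater than $e$. It takes each of its values on a set of the same measure. At most $m$ of these values make \eqref{eq:transfer} an $m$-th root of unity. So $Z_2$ occupies a proportion at most $m/e$ of the coset $G_Kg$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{The twisted trace}\label{ss:trace}

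Put
\[
\MM=(B(\LL)/{\rm tors})\otimes_{\OO_{M_0}}\OO\subset V,
\qquad \ord(y)=\sup\{j\in\Z:y\in\lambda^j\MM\}\quad(y\in\MM[1/p]).
\]
By Lemma \ref{lem:torsion}, $\MM$ is an increasing union of free $\OO$-modules of finite rank, each a direct summand of the next. Hence $\ord(y)$ is finite for $y\ne0$. The lattice $\MM$ is stable under $\Gamma$ and under $e_\nu$.

For a squarefree product $\fn$ of good primes, define
\[
x_\fn=\Bigl[\tau,\ g_{\fl,i}\prod_{\fq\mid\fn}g_{\fq,1}\Bigr],\qquad
y_\fn=e_\nu e_a\,\pi(\gamma x_\fn-x_\fn)\in\MM[1/p].
\]
The projector $e_a$ has a fixed denominator, so the numbers $\ord(y_\fn)$ are bounded below. Also $y_1\ne0$, by Proposition \ref{prop:nu}. We can therefore fix $\fc$ with
\begin{equation}\label{eq:min}
\mu:=\ord(y_\fc)=\min_\fn\ord(y_\fn)\in\Z .
\end{equation}

Let $\fd$ be a squarefree product of good primes not dividing $\fc$. For $b=(b_\fq)$ in the group $\Delta_\fd=\prod_{\fq\mid\fd}k_\fq^\times$, put $\sigma_b=\prod_{\fq\mid\fd}\sigma_{b_\fq}$.

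\begin{proposition}\label{prop:trace}
For every character $\chi:\Gamma\to\OO^\times$ of $p$-power order,
\[
z(\fd,\chi):=\sum_{b\in\Delta_\fd}\chi(\sigma_b)^{-1}\sigma_b\,y_{\fc\fd}\ne0 .
\]
\end{proposition}

\begin{proof}
The values of $\chi$ are congruent to $1$ modulo $\lambda$, and $y_{\fc\fd}\in\lambda^\mu\MM$ by \eqref{eq:min}. Applying \eqref{eq:norm} at each prime dividing $\fd$, we get
\begin{equation}\label{eq:cong}
z(\fd,\chi)\equiv\sum_{b\in\Delta_\fd}\sigma_by_{\fc\fd}
=\prod_{\fq\mid\fd}(a_\fq-\sigma_\fQ-\sigma_{\overline\fQ})\,y_\fc
\pmod{\lambda^{\mu+1}\MM}.
\end{equation}
On the $\OO[\Gamma]$-module generated by $y_\fc$, the group $\Gamma'$ acts by $\nu$, and $\Gamma_p$ acts through a finite $p$-group $G$. So each factor in the product acts as an element of the local ring $\OO[G]$. Its augmentation is $a_\fq-\nu(\sigma_\fQ)-\nu(\sigma_{\overline\fQ})$, so it is a unit by Lemma \ref{lem:unit}. Hence $y_\fc$ is an $\OO[\Gamma]$-multiple of the right side of \eqref{eq:cong}. Since $y_\fc\notin\lambda^{\mu+1}\MM$, that side is not in $\lambda^{\mu+1}\MM$ either.
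\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The assertion is invariant under equivariant isogeny. It passes to products on taking the union of the sets $\BB$ and the compositum of the fields $H$. So we may assume \eqref{eq:basic}, and we take the set $\BB$ of Section \ref{sec:good}.

\emph{1. The field.} Let $S'$ consist of $S$, the primes dividing $\fc$, and the primes of $F$ above $\Sigma\cup\{\ell\}$. Write $x_\fc=[\tau,g]$ with $g$ as in its definition. For $v\in S'$, choose a compact open subgroup
\[
W_v\subset (K_v^\times)^N\cap g_vU_vg_v^{-1}
\]
of $K_v^\times$. For $v\notin S'$, put $W_v=\OO_{K,v}^\times$. Let $H_0$ be the finite abelian extension of $K$ fixed by $\rec(\prod_v W_v)$. Let $H\supset H_0$ be a number field over which $A$, its $M$-action and an $M$-linear isogeny
\begin{equation}\label{eq:isog}
B\otimes_{M_0}M\longrightarrow A^{n_0}
\end{equation}
are defined. None of these choices involves $\delta$.

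\emph{2. The Galois action.} Let $\delta$ be as in the theorem. Let $\fd$ be the product of the primes $\fq\notin S'$ of $F$ at which $\delta$ is not a unit. They are all good. Put
\[
\chi=\iota\circ\chi_\delta:\Gamma\to M^\times\cap\OO^\times,\qquad z=z(\fd,\chi).
\]
By Proposition \ref{prop:trace}, $z\ne0$. We claim that
\begin{equation}\label{eq:eigen}
\sigma z=\chi(\sigma)z\qquad(\sigma\in G_{H_0}).
\end{equation}
It suffices to check this for $\sigma\in\rec(W_v)$, one place $v$ at a time.

If $v\nmid\fd$, then $\rec(W_v)$ fixes $x_{\fc\fd}$, and hence fixes $z$. It also lies in the kernel of $\chi$. For $v\in S'$ this holds because $W_v$ consists of $N$-th powers. For $v\notin S'$ it holds because $K(\sqrt[N]\delta)/K$ is unramified above $v$.

If $v=\fq$ divides $\fd$, then $W_\fq$ is generated by elements of three kinds:
\[
(u,u)\quad(u\in\OO_{F,\fq}^\times),\qquad
(u,1)\quad(u\equiv1\bmod\varpi),\qquad
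(b,1)\quad(b\in k_\fq^\times).
\]
The first two kinds fix $x_{\fc\fd}$, by \eqref{eq:stab}. The character $\chi_\delta$ is trivial on the second kind, since it is tame at $\fQ$. On the first kind its value is the product of the $N$-th power Hilbert symbols $(u,\delta)_\fQ$ and $(u,\delta)_{\overline\fQ}$, or the inverse of this product. As $u$ and $\delta$ lie in $F_\fq$, these two roots of unity are exchanged by $c$. Their product is therefore $1$. For the third kind, \eqref{eq:eigen} is immediate from the definition of $z$. This proves the claim.

\emph{3. The rank.} Let $V_\delta$ be the $M$-subspace of $B(\LL)\otimes_{\OO_{M_0}}M$ on which $G_{H_0}$ acts by $\chi$. It is finite-dimensional and stable under $\Gamma$. By \eqref{eq:eigen}, $z$ lies in $V_\delta\otimes_M\Qb_p$. Since $\gamma z=\nu(\gamma)z$, the $\Q$-linear map $\gamma$ on $V_\delta$ has an eigenvalue which is a root of unity of $\ell$-power order greater than $e$. Hence $\dim_\Q V_\delta\ge e$.

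By \eqref{eq:twist}, the isogeny \eqref{eq:isog} embeds $V_\delta$ in $(A_\delta(H)\otimes\Q)^{n_0}$. So $A_\delta(H)$ has rank at least $e/n_0\ge r_0$.

Finally, $A_\delta(H)$ is stable under an order of $M$. The identity component of its Zariski closure is a nonzero abelian subvariety stable under this order. Since $H_1(A(\C),\Q)$ has dimension one over $M$, that subvariety is all of $A_\delta$.
\end{proof}

\subsection{The values of $P$}

Let $P$ be as in Theorem \ref{thm:B} and write $t_j=u_j/u_0$. Then
\begin{equation}\label{eq:factor}
P(t)=c_0\prod_{j=1}^r\Nm_{F_j/F_0}\bigl(L_j(u)\bigr)^{e_j},\qquad c_0\in F_0^\times,\quad e_j\in\Z .
\end{equation}
Here $L_1=u_0$, each $L_j$ is a linear form over $\OO_{F_j}$, and the norms are pairwise non-proportional irreducible forms over $F_0$. By hypothesis the conjugates of $L_j$ over $F_0$ are linearly independent. Equivalently, its coefficients span $F_j$ over $F_0$. So, identifying $\OO_{F_0}^{k+1}$ with $\Z^n$, the map
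\[
L_j:\Z^n\longrightarrow\OO_{F_j}
\]
has finite cokernel. Put
\[
d_j=[F_j:\Q]\le n,\qquad Q_j(u)=\Nm_{F_j/\Q}L_j(u),\qquad Q=Q_1\cdots Q_r .
\]
Over $\Qb$, the form $Q$ is a product of pairwise non-proportional linear forms in $n$ variables. Indeed, factors lying over different embeddings of $F_0$ involve independent sets of coordinates, and those over the same embedding are non-proportional by \eqref{eq:factor}.

Fix $q_0\ge2\deg Q$ such that, for primes $q>q_0$, the form $Q$ is nonzero and squarefree modulo $q$, and $q$ divides the order of none of the cokernels. For such $q$, the zero set of $Q_j$ in $\F_q^n$ is a union of subspaces, one of index $\Nm\fP$ for each prime $\fP\mid q$ of $F_j$. As $j$ and $\fP$ vary, the hyperplanes among these are distinct.

Let $\rho_j(q)$ and $\rho(q)$ be the proportions of zeros of $Q_j$ and $Q$ in $\F_q^n$. Then $\rho_j(q)=\sum_{\fP\mid q}\Nm\fP^{-1}+O(q^{-2})$ and $\rho(q)=\sum_j\rho_j(q)+O(q^{-2})$. The prime ideal theorem gives
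\begin{equation}\label{eq:mertens}
\prod_{q_0<q<y}(1-\rho_j(q))\asymp\frac1{\log y},\qquad
\prod_{q_0<q<y}(1-\rho(q))\asymp\frac1{(\log y)^r}.
\end{equation}
In this subsection $X$ and $z$ are real parameters, and \emph{all implied constants depend only on the maps $L_j$ and on $q_0$}.

\begin{lemma}\label{lem:sieve}
There is a constant $0<\beta<1/4$ with the following property. Let $T$ be sufficiently large and $y\le T^\beta$. Let $\Lambda\subset\Z^n$ be a sublattice of finite index $I$, with a basis of vectors of length at most $X/T$. Suppose that $I$ has no prime factor less than $y$. For each prime $q_0<q<y$, let $\Omega_q\subset\F_q^n$ be a set of zeros of $Q$. Then
\[
\#\{u\in\Lambda\cap[-X,X]^n:\ u\bmod q\notin\Omega_q\ \text{ for }q_0<q<y\}
\asymp\frac{X^n}{I}\prod_{q_0<q<y}\Bigl(1-\frac{|\Omega_q|}{q^n}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $d\le T^{1/4}$ be a squarefree product of the sifting primes. Then $\Lambda/d\Lambda\simeq(\Z/d\Z)^n$, and each coset of $d\Lambda$ has
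\[
\frac{(2X)^n}{d^nI}\bigl(1+O(d/T)\bigr)
\]
points in the box. So the sum of the sieve remainders up to level $T^{1/4}$ is $O(X^nI^{-1}T^{-1/2})$. We have $|\Omega_q|/q^n\le(\deg Q)/q\le1/2$. Thus the sieve has bounded dimension, and the product in the statement is $\gg(\log T)^{-\deg Q}$. For small $\beta$, the fundamental lemma \cite[Lemma 6.3]{IK} gives upper and lower main terms within a factor two of $(2X)^nI^{-1}$ times this product.
\end{proof}

\begin{proposition}\label{prop:sieve}
There is $\varepsilon>0$, depending only on the $L_j$ and on $q_0$, with the following property. Let $\BB$ be a set of primes of natural density less than $\varepsilon$. For large $X$, there are $\gg X^n/(\log X)^r$ vectors $u\in\Z^n\cap[-X,X]^n$ such that $Q(u)$ is nonzero and has no prime factor $q>q_0$ in $\BB$.
\end{proposition}

\begin{proof}
Let $0<\eta<\beta$ be a constant to be chosen, and put
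\[
z=X^\eta,\qquad \mathcal X=X^n/(\log z)^r .
\]
Let $\mathcal A$ be the set of $u$ in the box such that $Q(u)$ has no prime factor in $(q_0,z)$. For large $X$, we have $Q(u)\ne0$ on $\mathcal A$. By Lemma \ref{lem:sieve} with $\Lambda=\Z^n$ and $T=X$,
\begin{equation}\label{eq:lower}
|\mathcal A|\gg\mathcal X .
\end{equation}
Fix $C\ge1$ with $|Q_j(u)|\le CX^{d_j}$ on the box, for all $j$. Suppose that $u\in\mathcal A$ and that $Q(u)$ has a prime factor $q>q_0$ in $\BB$. Then $q\ge z$, and $L_j(u)\in\fP$ for some $j$ and some prime $\fP\mid q$ of $F_j$. We count these $u$ in two cases.

\emph{1. The case $\Nm\fP>CX^{d_j}/z$.} Here $|Q_j(u)|/\Nm\fP<z$ and $q\ge(\Nm\fP)^{1/d_j}>X^{1/2}$. So $Q_j(u)$ has no prime factor in $[z,X^\beta)$. Apply Lemma \ref{lem:sieve} with $\Lambda=\Z^n$ and $y=X^\beta$. Take for $\Omega_q$ the zero set of $Q$ if $q<z$, and that of $Q_j$ if $q\ge z$. By \eqref{eq:mertens}, the number of $u$ in this case is
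\begin{equation}\label{eq:top}
\ll\mathcal X\,\frac{\log z}{\log X}=\eta\,\mathcal X .
\end{equation}

\emph{2. The case $\Nm\fP\le CX^{d_j}/z$.} The lattice $\Lambda=L_j^{-1}(\fP)$ has index $\Nm\fP$. By Minkowski's theorem, $\fP$ contains a nonzero element all of whose conjugates are $O(\Nm\fP^{1/d_j})$. Multiplying it by an integral basis gives $d_j$ independent elements of the same size. Multiply these by the order of the cokernel, lift them to $\Z^n$ by a fixed linear map, and add a fixed basis of $\ker L_j$. This gives $n$ independent vectors of $\Lambda$, and hence a basis, of length
\[
O(\Nm\fP^{1/d_j})=O(Xz^{-1/n}).
\]
So, for large $X$, Lemma \ref{lem:sieve} applies with $T=z^{1/(2n)}$ and $y=T^\beta<z$. It gives $|\mathcal A\cap\Lambda|\ll\mathcal X/\Nm\fP$. Summing over $j$ and $\fP$, the number of $u$ in this case is
\begin{equation}\label{eq:middle}
\ll\mathcal X\sum_{\substack{q\in\BB\\ z\le q\le X^{n+1}}}\frac1q
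\ \le\ \mathcal X\Bigl(\varepsilon\log\frac{n+1}\eta+o(1)\Bigr).
\end{equation}

The implied constants do not depend on $\eta$, $\varepsilon$ or $\BB$. Choose first $\eta$ and then $\varepsilon$ so small that each of the bounds \eqref{eq:top} and \eqref{eq:middle} is less than a third of the lower bound \eqref{eq:lower}. The remaining elements of $\mathcal A$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\varepsilon$ from Proposition \ref{prop:sieve}, and then $\BB$ from Theorem \ref{thm:A}. Let $\Sigma$ consist of the primes up to $q_0$ and those above which $c_0$ is not a unit. Let $H$ be the corresponding field.

Let $u$ be a vector counted in Proposition \ref{prop:sieve}, and let $t\in F_0^k$ be the associated point. By \eqref{eq:factor}, $P(t)$ is nonzero and is a unit above $\BB\setminus\Sigma$. So the $H$-points are Zariski dense in the fibre $A_{P(t)}$ of $Y(A,P)$.

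Only $O(X^{n-1})$ vectors in the box give points $t$ on any fixed hypersurface. Hence the points $t$ just found are Zariski dense in $\mathbb A^k$. It follows that $Y(A,P)(H)$ is Zariski dense.
\end{proof}

\section{The example $x^3+y^3+z^n=1$}\label{sec:example}

Let $A$ be the Jacobian of the Fermat curve $x^N+y^N=1$. It is a CM abelian variety. Let $\iota(\zeta)$ be induced by $(x,y)\mapsto(\zeta^{-1}x,\zeta^{-1}y)$. Multiplying both coordinates by $\sqrt[N]\delta$ identifies $A_\delta$ with the Jacobian of $x^N+y^N=\delta$. Theorem \ref{thm:A} with $F_0=\Q$ and $\Sigma=\emptyset$ gives Theorem \ref{thm:intro}(1).

For $N=3$, the variety $Y(A,P)$ is birational to \eqref{eq:surface}. If the roots of $P$ lie in a CM field, take for $F_0$ its maximal real subfield. The irreducible factors of $P$ over $F_0$ have degree at most two, so Theorem \ref{thm:B} gives Theorem \ref{thm:intro}(2). Taking $P=1-z^n$ gives the first surface in Theorem \ref{thm:intro}(3).

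For the second surface, take $N=4$ and let $A$ be the smooth projective model of $x^2+y^4=1$, with a point at infinity as origin. The automorphisms
\[
\iota(\zeta)(x,y)=(\zeta^{-2}x,\zeta^{-1}y)
\]
fix the origin, and show that $A$ has CM by $\Z[\sqrt{-1}]$. The twist $A_\delta$ is $x^2+y^4=\delta$. Theorem \ref{thm:B} with $P=1-z^n$ completes the proof of Theorem \ref{thm:intro}.

We finish by checking that the first surface is not covered by the rational or K3 cases, nor by a non-torsion section. Let $n\ge7$ be prime. The surface $x^3+y^3=1-z^n$ has $n$ fibres of type IV, and a fibre of type IV or IV$^*$ at infinity. Its geometric genus is $\lceil n/3\rceil-1\ge2$, so it has Kodaira dimension one.

A section of infinite order over $\Qb$ would give a nonconstant map from the curve $w^3=1-z^n$ to the Fermat cubic $E$. The Jacobian of this curve has dimension $n-1$ and CM by the field $\Q(\mu_{3n})$, so it would be isogenous to $E^{n-1}$. The automorphism $w\mapsto e^{2\pi i/3}w$ would then be central in its endomorphism algebra, and would act on differentials by a scalar. But $dz/w$ and $dz/w^2$ are both holomorphic, and they have different eigenvalues. So the generic fibre has rank zero over $\Qb(z)$. Nevertheless, by Theorem \ref{thm:A} and Proposition \ref{prop:sieve}, for each $r_0$ there is a number field over which infinitely many fibres have rank at least $r_0$.

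\end{document}
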